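\documentclass[12pt]{article}
\usepackage[a4paper,hmargin={2.5cm,2.5cm},vmargin={3cm,3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cl}[prop]{Claim}

\def\GL{\operatorname{GL}}
\def\Sp{\operatorname{Sp}}
\def\dist{\operatorname{dist}}
\def\Res{\operatorname{Res}}
\def\tr{\operatorname{tr}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\hpsi{\widehat\psi}
\def\hphi{\widehat\phi}

\begin{document}

\title{The exact rate of Anderson localisation\\ for quasi-one-dimensional random operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Klein, Lacroix and Speis, and more recently Macera and Sodin, proved that the eigenfunctions of a random operator on a strip of width $W$ decay at least at the rate of the slowest Lyapunov exponent $\gamma_W$. It has long been conjectured that none of them decays faster. We prove this conjecture, on the line and on the half-line, and show that all the eigenvalues are simple. The distribution may be singular, the hopping may be random, and only a first logarithmic moment is required. We also find the exact rate of decay of the eigenfunction correlator.

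Localisation itself turns out to need no algebraic assumption: for arbitrary independent, identically distributed coefficients with a logarithmic moment, the spectrum is pure point wherever $\gamma_W>0$. An example with an irreducible random potential and an absolutely continuous component of the spectrum disproves a conjecture of Macera and Sodin.
\end{abstract}

\section{Introduction}

\subsection{The operator and its Lyapunov exponents}

Fix $W\geq1$. Let $(L_x,V_x)$, $x\in\Z$, be independent, identically distributed pairs of real $W\times W$ matrices, with $L_x$ invertible and $V_x$ symmetric. The two matrices of a pair may depend on each other. Our standing assumption is
\begin{enumerate}
\item[(A$_0$)] $\EE\log\big(1+\|V_0\|+\|L_0\|+\|L_0^{-1}\|\big)<\infty$.
\end{enumerate}
We study the operator
\begin{equation}\label{eq:op}
(H\psi)(x)=L_x\psi(x+1)+V_x\psi(x)+L_{x-1}^\intercal\psi(x-1)
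\end{equation}
in $\ell_2(\Z\to\mathbb C^W)$. Almost surely $\sum\|L_x\|^{-1}$ diverges on both half-lines, so $H$ is essentially self-adjoint on the finitely supported sequences by Carleman's criterion \cite[Chapter VII]{Ber}.

A \emph{solution} at energy $E\in\R$ is any $\psi:\Z\to\R^W$ which satisfies $H\psi=E\psi$ pointwise. Equivalently, $\hpsi(x+1)=T_x(E)\hpsi(x)$, where
\[
\hpsi(x)=\binom{\psi(x)}{L_{x-1}^\intercal\psi(x-1)}~,\qquad
T_x(E)=\begin{pmatrix}L_x^{-1}(E-V_x)&-L_x^{-1}\\ L_x^\intercal&0\end{pmatrix}.
\]
For $u=\binom pq$ and $u'=\binom{p'}{q'}$ in $\R^{2W}$ let $Ju=\binom{-q}{p}$ and $\omega(u,u')=Ju\cdot u'=p\cdot q'-q\cdot p'$. Multiplying out, one gets the Wronskian identity
\begin{equation}\label{eq:wr}
\omega\big(T_x(E)u,T_x(E')u'\big)=\omega(u,u')+(E-E')\,p\cdot p'~.
\end{equation}
Thus the $T_x(E)$ are independent, identically distributed elements of $\Sp(2W,\R)$, and (A$_0$) says precisely that $\log\|T_0(E)\|$ is integrable. For $a\leq b$ put $\Phi_{b,a}=T_{b-1}\cdots T_a$ and $\Phi_{a,b}=\Phi_{b,a}^{-1}$. The Lyapunov exponents $\gamma_1(E)\geq\dots\geq\gamma_{2W}(E)$ are given by
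\[
\Gamma_k(E)=\gamma_1(E)+\dots+\gamma_k(E)=\lim_{n\to\infty}\frac1n\,\EE\log\|{\wedge^k}\Phi_{n,0}(E)\|~,\qquad\Gamma_0=0~.
\]
The singular values of a symplectic matrix $\Phi$ come in reciprocal pairs, whence
\begin{equation}\label{eq:dual}
\|{\wedge^k}\Phi\|=\|{\wedge^k}\Phi^{-1}\|=\|{\wedge^{2W-k}}\Phi\|~,\qquad \gamma_{2W+1-k}=-\gamma_k~.
\end{equation}

Let $\mathcal Z$ be the set of $E\in\R$ for which the support of $T_0(E)$ generates a Zariski dense subgroup of $\Sp(2W,\R)$. By the theorem of Goldsheid and Margulis \cite{GM},
\begin{equation}\label{eq:GM}
\gamma_1(E)>\dots>\gamma_W(E)>0\qquad(E\in\mathcal Z)~.
\end{equation}
Some of our results use the assumption
\begin{enumerate}
\item[(Z)] $\mathcal Z$ contains at least one energy.
\end{enumerate}
It implies that $\R\setminus\mathcal Z$ is finite (Claim~\ref{cl:Z}).

For comparison, Macera and Sodin \cite{MS} take $L_0$ and $V_0$ independent, with supports $\mathcal L$ and $\mathcal V$, and assume that
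\begin{enumerate}
\item[(A)] $\|V_0\|$, $\|L_0\|$ and $\|L_0^{-1}\|$ have a finite moment of some positive order;
\item[(B)] $\mathcal L$ meets the Zariski closure of the group generated by $\mathcal L\mathcal L^{-1}$;
\item[(C)] the matrices in $\mathcal V$ have no non-trivial common invariant subspace, and two of them differ by a matrix of rank one.
\end{enumerate}
Relying on the work of Goldsheid \cite{G95}, they show that (B) and (C) give $\mathcal Z=\R$ \cite[Section 3.2]{MS}. Hence (A$_0$) and (Z) are weaker than (A)--(C). They hold for the Anderson model on a strip with any non-degenerate single-site distribution having a logarithmic moment, for instance a Bernoulli one.

\subsection{The main results}

\begin{thm}\label{thm:1}
Assume (A$_0$) and (Z). Almost surely the spectrum of $H$ is pure point, all the eigenvalues are simple, and every eigenpair $(E,\psi)$ satisfies
\begin{equation}\label{eq:thm1}
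\lim_{x\to\pm\infty}\frac1{|x|}\log\|\psi(x)\|=-\gamma_W(E)<0~.
\end{equation}
\end{thm}

Pure point spectrum in one dimension goes back to Goldsheid, Molchanov and Pastur \cite{GMP}. Singular distributions were first handled by Carmona, Klein and Martinelli \cite{CKM} for $W=1$, and by Klein, Lacroix and Speis \cite{KLS} for the Anderson model on a strip. The upper bound in (\ref{eq:thm1}) is due to \cite{KLS} for that model, and to \cite{MS} under (A)--(C).

For $W=1$, the matching lower bound follows from the work of Craig and Simon \cite{CS}. For $W\geq2$ it is stated as a conjecture in \cite[Remark 1.1]{MS} and, on the half-line, by Goldsheid and Sodin \cite{GS}, who trace the question back to the 1980s. The best earlier result known to us is that of \cite{GS}. It requires a regular, compactly supported distribution, and asserts that the rate of decay is $\gamma_W$ along some subsequence and is strictly slower than $\gamma_1$ along every subsequence. Simplicity of the eigenvalues was known for Anderson models with absolutely continuous distributions; see Simon \cite{Sim} and Jak\v si\'c--Last \cite{JL}.

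As to the moment assumption, it was suggested in \cite[Section 4]{MS} that a sufficiently high logarithmic moment could replace (A). Hurtado \cite{Hur} proved spectral localisation for the Anderson model with $W=1$ when $\EE\log_+^p|V_0|<\infty$ for some $p>11$. Theorem~\ref{thm:1} reaches $p=1$ for all $W$; below this threshold the expectations defining the Lyapunov exponents need not be finite.

Our second result has no algebraic hypothesis.

\begin{thm}\label{thm:2}
Assume (A$_0$) only. Almost surely, the restriction of $H$ to the spectral subspace of the set $\{E:\gamma_W(E)>0\}$ has pure point spectrum, and for every eigenpair $(E,\psi)$ with $\gamma_W(E)>0$ each of the two limits
\[
\lim_{x\to\pm\infty}\frac1{|x|}\log\|\hpsi(x)\|
\]
exists and belongs to $\{-\gamma_1(E),\dots,-\gamma_W(E)\}$. In particular, $H$ has pure point spectrum if $\gamma_W$ has at most countably many zeros.
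\end{thm}

For general ergodic coefficients, positivity of $\gamma_W$ only leads to singularity of the spectral measures (see \cite{KS}, and \cite{WZZ} for recent work). The single-scale proofs of localisation for singular distributions \cite{B+,JZ,GK,MS} rest on large deviation estimates which are uniform in energy, and obtain them from irreducibility. Theorem~\ref{thm:2} shows that independence and positivity suffice.

Macera and Sodin conjectured \cite[Section 4]{MS} that their theorems remain true without (B). By Theorem~\ref{thm:2}, their upper bound on the eigenfunctions indeed needs neither (B) nor (C). Their assertion that the whole spectrum is pure point, however, does not survive.

\begin{prop}\label{prop:ex}
There is an operator with $W=3$, constant hopping and Bernoulli potential which satisfies (A) and (C), and whose absolutely continuous spectrum contains $[-2,2]$.
\end{prop}

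Finally, we turn to dynamical localisation. Let $H_\Lambda$ be the restriction of $H$ to a finite interval $\Lambda\subset\Z$. As in \cite{MS}, the eigenfunction correlator of a compact interval $I\subset\R$ is
\[
Q_I(x,y)=\sup_{\Lambda\ni x,y}\ \sup_{|f|\leq\mathbf 1_I}\|f(H_\Lambda)_{x,y}\|~.
\]

\begin{thm}\label{thm:3}
Assume (A$_0$), and let $I\subset\mathcal Z$ be a compact interval. Almost surely, for every $y\in\Z$,
\begin{equation}\label{eq:thm3}
\limsup_{x\to\pm\infty}\frac1{|x|}\log Q_I(x,y)\leq-\min_{E\in I}\gamma_W(E)~.
\end{equation}
If $I$ has positive length and lies in the almost sure spectrum of $H$, then the limit exists and is equal to the right-hand side.
\end{thm}

Under (A), the inequality (\ref{eq:thm3}) is contained in \cite[Theorems 2 and 3]{MS}. The half-line version of Theorem~\ref{thm:1} appears in Section~\ref{s:gen}.

\subsection{Main ingredients of the proof}\label{s:ingr}

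Under (A$_0$), large deviations need not be exponentially unlikely. We shall see that the obstruction can be confined to an event which does not depend on the energy, and hence does not enter any union bound over energies.

Fix a compact interval $I\subset\R$ and let $\xi_x=\max_{E\in I}\log\|T_x(E)\|$. These variables are non-negative and integrable, and $\|L_x^{\pm1}\|\leq e^{\xi_x}$. For $0<\epsilon<1$ choose $R_\epsilon\geq1$ such that $\EE\,\xi_0\mathbf 1_{\xi_0>R_\epsilon}\leq\epsilon/(40W)$. A segment $[a,b)\subset\Z$ is called \emph{$(\epsilon,n)$-tame} if
\[
\sum_{a\leq x<b}\xi_x\mathbf 1_{\xi_x>R_\epsilon}\leq\frac{\epsilon n}{10W}~.
\]
By the law of large numbers, almost surely all the segments in $[-n,n)$ are $(\epsilon,n)$-tame once $n$ is large enough. For a subspace $F\subset\R^{2W}$, let $e_F$ be the wedge product of an orthonormal basis of $F$. Recall that $F$ is isotropic if $\omega$ vanishes on it.

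\begin{prop}\label{prop:LD}
Assume (A$_0$).
\begin{enumerate}
\item[(a)] For every $E\in I$ and $0<\epsilon<1$ there are $C,c>0$ such that, whenever $0\leq b-a\leq2n$ and $1\leq k\leq W$,
\begin{equation}\label{eq:LD}
\PP\Big\{[a,b)\text{ is $(\epsilon,n)$-tame},\ \big|\log\|{\wedge^k}\Phi_{b,a}(E)\|-(b-a)\Gamma_k(E)\big|>\epsilon n\Big\}\leq Ce^{-cn}~.
\end{equation}
\item[(b)] If $I\subset\mathcal Z$, then the $\gamma_j$ are continuous on $I$, and $C,c$ can be chosen independently of $E\in I$. Moreover, the norm in (\ref{eq:LD}) can then be replaced by $\|{\wedge^k}\Phi_{b,a}(E)^{\pm1}e_F\|$, uniformly over the isotropic subspaces $F$ of dimension $k$.
\end{enumerate}
\end{prop}

This is proved in Section~\ref{s:tm}. Theorem~\ref{thm:2} uses only part (a). Uniformity in $E$ is supplied by Egorov's theorem, and no Wegner estimate is needed, since the norms of the transfer matrices over all subsegments already control the solutions.

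The lower bound in Theorem~\ref{thm:1} comes from resampling. Suppose that an eigenfunction $\psi$ decays too fast. Replace the coefficients to the right of a distant site $m$ by an independent copy. With probability bounded away from zero, the new operator also has a fast eigenfunction, close to $\psi$. The Wronskian identity then forces the direction of $\hpsi(m)$ to be exponentially close to a subspace of dimension $W+1$ which is determined by the new operator. This subspace is independent of the original coefficients to the right of $m$, so their transfer matrices are unlikely to contract any of its vectors at a rate exceeding $\gamma_W$.

\section{Proof of the main theorems}

Throughout this section $I$ is a fixed compact interval, and we work on the event of full probability on which
\begin{equation}\label{eq:lln}
\frac1n\sum_{0\leq\pm x\leq n}\xi_x\longrightarrow\EE\xi_0~,\qquad\text{and hence}\qquad\max_{|x|\leq n+1}\xi_x=o(n)~.
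\end{equation}

\subsection{Regular segments; the main technical proposition}

We call a segment $[a,b)$ \emph{$(\epsilon,n,E)$-regular} if
\begin{equation}\label{eq:reg}
\big|\log\|{\wedge^k}\Phi_{b,a}(E)\|-(b-a)\Gamma_k(E)\big|\leq\epsilon n~,\qquad1\leq k\leq W~.
\end{equation}
By (\ref{eq:dual}), the same inequality then holds for all $0\leq k\leq2W$, and also for $\Phi_{a,b}$. Let $D=\{0\}\times\R^W$. This subspace is isotropic, and $\hpsi(x)\in D$ if and only if $\psi(x)=0$. A regular segment is called \emph{strongly regular} if (\ref{eq:reg}) with $k=W$ remains true when the norm is replaced by either of the two quantities $\|{\wedge^W}\Phi_{b,a}(E)^{\pm1}e_D\|$.

Set
\[
p_n(\epsilon,E)=\max_{0\leq b\leq2n}\PP\big\{[0,b)\text{ is $(\epsilon,n)$-tame but not $(\epsilon,n,E)$-regular}\big\}~.
\]
A compact set $K\subset I$ is called \emph{uniform} if the restrictions of the $\gamma_j$ to $K$ are continuous and $\sup_{E\in K}p_n(\epsilon,E)=O(n^{-7})$ for each $\epsilon\in\{\frac12,\frac13,\dots\}$. If $I\subset\mathcal Z$, then $I$ itself is uniform, by Proposition~\ref{prop:LD}(b).

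\begin{prop}\label{prop:main}
Assume (A$_0$), and let $K$ be uniform. Almost surely, for every $\epsilon>0$ there is $n_0$ with the following property. For all $n\geq n_0$ and all $E\in K$ there is a site $z\in[-n,n)$ such that every segment in $[-n,n)$ not containing $z$ is $(\epsilon,n,E)$-regular. If $K=I\subset\mathcal Z$, the same holds with strongly regular segments.
\end{prop}

For $W=1$, a description of this kind, with one exceptional site for each energy, was found by Gorodetski and Kleptsyn \cite{GK}.

\subsection{From norms to solutions}

The next claim is deterministic. It is close in spirit to the avalanche principle of Goldstein and Schlag \cite{GSch}.

\begin{cl}\label{cl:shape}
Suppose that $\epsilon n\geq1$ and that all the segments in $[\alpha,\beta)$ are $(\epsilon,n,E)$-regular. Write $\gamma_W=\gamma_W(E)$. Then every solution at energy $E$ satisfies
\begin{equation}\label{eq:shape}
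\|\hpsi(x)\|\leq e^{C\epsilon n}\Big(e^{-\gamma_W(x-\alpha)}\|\hpsi(\alpha)\|+e^{-\gamma_W(\beta-x)}\|\hpsi(\beta)\|\Big)~,\qquad\alpha\leq x\leq\beta~,
\end{equation}
where $C$ depends only on $W$. If these segments are strongly regular, then also
\begin{equation}\label{eq:dir}
\|\Phi_{y,x}(E)u\|\geq e^{\gamma_W|y-x|-2\epsilon n}\|u\|~,\qquad u\in D~,\quad x,y\in[\alpha,\beta]~.
\end{equation}
\end{cl}

\begin{proof}
Let $v_1,\dots,v_{2W}$ be orthonormal right singular vectors of $\Phi_{\beta,\alpha}$, in the order of decreasing singular values. Put $w_k=\Phi_{x,\alpha}v_k$ and $t=x-\alpha$. Then
\[
\|w_1\wedge\dots\wedge w_k\|\leq e^{t\Gamma_k+\epsilon n}~.
\]
Writing $w_i=\Phi_{\beta,x}^{-1}\Phi_{\beta,\alpha}v_i$ and using (\ref{eq:dual}), we also get
\[
\|w_k\wedge\dots\wedge w_{2W}\|\leq\frac{\|{\wedge^{k-1}}\Phi_{\beta,x}\|}{\|{\wedge^{k-1}}\Phi_{\beta,\alpha}\|}\leq e^{-t\Gamma_{k-1}+2\epsilon n}~.
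\]
Any system of vectors obeys
\[
\|w_k\|\,\|w_1\wedge\dots\wedge w_{2W}\|\leq\|w_1\wedge\dots\wedge w_k\|\,\|w_k\wedge\dots\wedge w_{2W}\|~.
\]
Indeed, neither side changes if the $w_i$ with $i\neq k$ are projected onto $w_k^\perp$, after which the inequality expresses the submultiplicativity of volume. In our case $\|w_1\wedge\dots\wedge w_{2W}\|=1$, so $\|w_k\|\leq e^{t\gamma_k+3\epsilon n}$.

The matrix $B_x$ with the columns $e^{-t\gamma_k}w_k$ has determinant $\pm1$, therefore $\|B_x^{\pm1}\|\leq e^{C\epsilon n}$. The $k$-th coordinate of $B_x^{-1}\hpsi(x)$ is a constant multiple of $e^{\gamma_kx}$. Comparing it with its value at $\beta$ for $k\leq W$, and with its value at $\alpha$ for $k>W$, we obtain (\ref{eq:shape}).

For a unit vector $u\in D$ we have $\|{\wedge^W}\Phi_{y,x}\,e_D\|\leq\|\Phi_{y,x}u\|\,\|{\wedge^{W-1}}\Phi_{y,x}\|$, which gives (\ref{eq:dir}).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

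We adapt the counting of intervals from \cite[Section 2.3]{MS} (see also \cite{JZ}) to an arbitrary compact set of energies. Fix $\epsilon\in\{\frac12,\frac13,\dots\}$; it suffices to prove the assertion with $7\epsilon$ in place of $\epsilon$. After cutting $K$ into finitely many compact pieces, we may assume that $|\Gamma_k(E)-\overline\Gamma_k|\leq\epsilon$ on $K$ for some numbers $\overline\Gamma_k$.

For a segment $S=[a,b)\subset[-n,n)$, let $\Res(S)$ be the set of $E\in I$ such that
\[
\big|\log\|{\wedge^k}\Phi_{b,a}(E)\|_{\mathrm{HS}}-(b-a)\overline\Gamma_k\big|\geq4\epsilon n\quad\text{for some }1\leq k\leq W~.
\]
The Hilbert--Schmidt norm is comparable to the operator norm, so for large $n$ and $E\in K$
\begin{equation}\label{eq:sandwich}
S\text{ is not $(7\epsilon,n,E)$-regular}\ \Longrightarrow\ E\in\Res(S)\ \Longrightarrow\ S\text{ is not $(\epsilon,n,E)$-regular}.
\end{equation}
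The squared Hilbert--Schmidt norms are polynomials in $E$ of degree at most $4Wn$. Hence $\Res(S)$ is closed and has at most $Cn$ connected components. From each component which meets $K$, select the leftmost point belonging to $K$. This gives a set $X(S)\subset K$ of at most $Cn$ points, which depends only on the coefficients in $S$.

Suppose that $E\in K\cap\Res(S)\cap\Res(S')$, and consider the points selected from the two components containing $E$. The larger of them lies between the smaller one and $E$, and thus belongs to both components. Therefore $X(S)$ meets $\Res(S')$, or $X(S')$ meets $\Res(S)$.

If $S$ and $S'$ are disjoint, we can condition on the coefficients in $S$ and use (\ref{eq:sandwich}) to get
\[
\PP\big\{S'\text{ is $(\epsilon,n)$-tame},\ X(S)\cap\Res(S')\neq\varnothing\big\}\leq Cn\sup_{E\in K}p_n(\epsilon,E)=O(n^{-6})~.
\]
There are $O(n^4)$ pairs of segments, and eventually all the segments are tame. By the Borel--Cantelli lemma, the following holds almost surely for large $n$: for every $E\in K$, any two segments in $[-n,n)$ which are not $(7\epsilon,n,E)$-regular intersect. Pairwise intersecting segments have a common site, which we take as $z$.

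If $K=I\subset\mathcal Z$, we include the quantities $\|{\wedge^W}\Phi_{b,a}(E)^{\pm1}e_D\|$ in the definition of $\Res(S)$. Their squares are again polynomials of degree at most $4Wn$, and Proposition~\ref{prop:LD}(b) provides the bound on the probabilities. \qed

\subsection{Spectral localisation: proof of Theorem~\ref{thm:2}}\label{s:pf2}

The measure $\rho(B)=\sum_x(1+x^2)^{-1}\tr\mathbf 1_B(H)_{x,x}$ has the same null sets as the spectral resolution of $H$. By the generalised eigenfunction expansion \cite{Ber}, for $\rho$-almost every $E$ there is a non-zero polynomially bounded solution at energy $E$. (One takes a column of the density of $\mathbf 1_{\bullet}(H)_{x,y}$ with respect to $\rho$, viewed as a function of $x$.)

The measure $\EE\rho$ is finite and deterministic. The functions $\gamma_j$ and $p_n(\epsilon,\cdot)$ are Borel, and $n^7p_n(\epsilon,E)\to0$ for each $E\in I$ by Proposition~\ref{prop:LD}(a). The theorems of Egorov and Lusin yield uniform sets $K_1,K_2,\dots$ with $\EE\rho(I\setminus\bigcup K_i)=0$. Thus almost surely $\rho(I\setminus\bigcup K_i)=0$; in particular, every eigenvalue in $I$ lies in one of the $K_i$. It is therefore enough to treat one uniform set $K$, on the event provided by Proposition~\ref{prop:main}.

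Let $E\in K$ satisfy $\gamma_W(E)>0$, and let $\psi\neq0$ be a polynomially bounded solution at energy $E$. By (\ref{eq:lln}), $\|\hpsi(x)\|\leq e^{o(n)}$ for $|x|\leq n$. Apply (\ref{eq:shape}) with $x=0$ on whichever of the intervals $[-n,z]$, $[z+1,n]$ contains the origin:
\[
0<\|\hpsi(0)\|\leq\exp\big(C\epsilon n-\gamma_W(E)(|z|-1)+o(n)\big)~.
\]
Hence $|z|\leq(C+1)\epsilon n/\gamma_W(E)$ for large $n$. As $\epsilon$ is arbitrary, we conclude:
\begin{equation}\label{eq:R}
\begin{gathered}
\text{for every $\epsilon>0$ and all large $n$, the segments contained}\\
\text{in $[-n,-\epsilon n)$ or in $[\epsilon n,n)$ are $(\epsilon,n,E)$-regular.}
\end{gathered}
\end{equation}
If $K=I\subset\mathcal Z$, they are strongly regular. By (\ref{eq:lln}), the sites with $|x|\leq\epsilon n$ change $\log\|{\wedge^k}\Phi_{\pm n,0}(E)\|$ by $O(\epsilon n)$. Consequently,
\begin{equation}\label{eq:lyapreg}
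\lim_{n\to\infty}\frac1n\log\|{\wedge^k}\Phi_{\pm n,0}(E)\|=\Gamma_k(E)~,\qquad1\leq k\leq2W~.
\end{equation}

We now use the deterministic form of the Oseledets theorem \cite[Proposition 1.3]{Ru}. It states that if $\limsup\frac1n\log\|A_n\|\leq0$ and $\frac1n\log\|{\wedge^k}(A_n\cdots A_1)\|\to\gamma_1+\dots+\gamma_k$ for all $k$, then $\lim\frac1n\log\|A_n\cdots A_1v\|$ exists for every $v$, and the vectors for which it is at most $t$ form a subspace of dimension $\#\{j:\gamma_j\leq t\}$. Thus for every solution $\phi$ at energy $E$ the limits
\[
\lambda^\pm(\phi)=\lim_{x\to\pm\infty}\frac1{|x|}\log\|\hphi(x)\|
\]
exist (with $\lambda^\pm(0)=-\infty$), and
\begin{equation}\label{eq:filt}
\dim\{\phi:\lambda^\pm(\phi)\leq t\}=\#\{j:\gamma_j(E)\leq t\}~,\qquad t\in\R~.
\end{equation}
Since $\lambda^\pm(\psi)\leq0<\gamma_W(E)$, both numbers $\lambda^\pm(\psi)$ lie in $\{-\gamma_1(E),\dots,-\gamma_W(E)\}$. In particular, $E$ is an eigenvalue. So the restriction of $\rho$ to $I\cap\{\gamma_W>0\}$ is carried by the countable set of eigenvalues. The argument applies to every real eigenfunction with $E\in I$ and $\gamma_W(E)>0$; complex ones are split into their real and imaginary parts. It remains to exhaust $\R$ by countably many intervals $I$. \qed

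\subsection{The exact rate: proof of Theorem~\ref{thm:1}}\label{s:pf1}

A deterministic energy $E$ is almost surely not an eigenvalue: the numbers $\EE\tr\mathbf 1_{\{E\}}(H)_{x,x}$ do not depend on $x$, and their sum is at most $2W$. As $\R\setminus\mathcal Z$ is finite, Theorem~\ref{thm:2} and (\ref{eq:GM}) show that the spectrum is pure point, and it suffices to study the eigenvalues in a compact interval $I\subset\mathcal Z$. Almost surely, all of them satisfy (\ref{eq:R}) with strongly regular segments, as well as (\ref{eq:lyapreg}) and (\ref{eq:filt}).

By (\ref{eq:GM}) and continuity, there is $0<\kappa<1$ such that on $I$
\[
\gamma_W\geq\kappa~,\qquad\gamma_j-\gamma_{j+1}\geq\kappa\quad(1\leq j<W)~.
\]
Put $M=\EE\xi_0+1$, so that $\gamma_1<M$ on $I$. We write $\langle\psi,\phi\rangle_m=\sum_{x<m}\psi(x)\cdot\phi(x)$, and denote the corresponding norm by $\|\cdot\|_m$.

\paragraph{Step 1: fast eigenfunctions.} Let $E\in I$ be an eigenvalue, and let $\mathcal M$ be the $W$-dimensional space of solutions with $\lambda^-<0$. By (\ref{eq:wr}), the Wronskian of two elements of $\mathcal M$ is constant; it tends to zero at $-\infty$, so $\{\hphi(m):\phi\in\mathcal M\}$ is isotropic for every $m$.

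The Lyapunov exponents are distinct, hence the dimension in (\ref{eq:filt}) jumps by one at each of them. Therefore the minimum of $\lambda^+$ over $\mathcal M\setminus\{0\}$ is attained on exactly one line. This line is spanned by a normalised eigenfunction $\psi$, and $\lambda^+(\psi)=-\gamma_j(E)$ for some $j\leq W$. We call $(E,\psi)$ a \emph{fast pair} if $j<W$.

\begin{cl}\label{cl:fast}
Almost surely there are no fast pairs with $E\in I$.
\end{cl}

If $j=W$, every element of $\mathcal M$ not proportional to $\psi$ has $\lambda^+>-\gamma_W(E)$, and hence grows exponentially. The claim thus implies that all the eigenvalues in $I$ are simple, and that $\lambda^+(\psi)=-\gamma_W(E)$. We prove it in Steps 2 and 3, where we may assume that $W\geq2$.

\paragraph{Step 2: the other solutions at the energy of a fast pair.} For a fast pair $(E,\psi)$, let
\[
\mathcal N=\{\phi\in\mathcal M:\hphi(0)\perp\hpsi(0)\}~,\qquad\dim\mathcal N=W-1~.
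\]
The non-zero elements of $\mathcal N$ have $\lambda^+\geq-\gamma_{j+1}$. Let us check that, uniformly in $\phi\in\mathcal N$,
\begin{equation}\label{eq:N}
\|\phi\|_m\leq e^{\gamma_{j+1}m+o(m)}\|\hphi(m)\|~,\qquad m\to+\infty~.
\end{equation}
Choose a basis of $\mathcal N$ on which $\lambda^+$ takes distinct values, and extend it to a basis $\phi_1,\dots,\phi_{2W}$ of the space of all solutions, numbered so that $\lambda^+(\phi_i)=\gamma_i$. The matrix with the columns $e^{-\gamma_ix}\hphi_i(x)$ has a constant non-zero determinant, and its norm is at most $e^{o(m)}$ for $0\leq x\leq m$. The norm of its inverse is then also at most $e^{o(m)}$. The expansion of $\phi\in\mathcal N$ involves only those $\phi_i$ for which $\gamma_i\geq-\gamma_{j+1}$, and $\gamma_{j+1}>0$. Hence
\[
\|\hphi(x)\|\leq e^{\gamma_{j+1}m+o(m)}\|\hphi(m)\|~,\qquad0\leq x\leq m~.
\]
Also, $\sum_{x<0}\|\phi(x)\|^2$ is bounded by a constant multiple of $\|\hphi(0)\|^2$ on the finite-dimensional space $\mathcal M$. This proves (\ref{eq:N}).

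Set $\ell=\lfloor\kappa m/(8M)\rfloor$. We have $\|\hpsi(m)\|=e^{-\gamma_jm+o(m)}$ and $\gamma_j\geq\gamma_{j+1}+\kappa\geq\gamma_W+\kappa$. Together with (\ref{eq:N}) and (\ref{eq:lln}), this gives for all large $m$
\begin{align}
\|\hpsi(m)\|&\leq e^{-\kappa m}~,\label{eq:i}\\
\|\hpsi(m)\|\,\|\phi\|_m&\leq e^{-\kappa m/2}\|\hphi(m)\|\qquad(\phi\in\mathcal N)~,\label{eq:ii}\\
\|\hpsi(m+\ell)\|&\leq e^{-(\gamma_W(E)+\kappa/2)\ell}\|\hpsi(m)\|~,\label{eq:iii}\\
\xi_m+\dots+\xi_{m+\ell-1}&\leq M\ell~.\label{eq:iv}
\end{align}

\paragraph{Step 3: resampling.} Fix a finitely supported unit vector $\chi\in\ell_2(\Z\to\R^W)$, and let $\mathcal A$ be the event that there is a fast pair with $E\in I$ and $\|\psi-\chi\|<\frac15$. Countably many such balls cover the unit sphere, so it suffices to show that $\PP(\mathcal A)=0$.

The eigenfunctions of two different fast pairs are orthogonal or opposite, so on $\mathcal A$ the pair is unique. The conditions defining it, including (\ref{eq:lyapreg}), are Borel. By the Lusin--Souslin theorem, $\mathcal A$ is measurable, and on it $E$, $\psi$ and $\mathcal N$ are measurable functions of the coefficients. Let $\mathcal A_m\subset\mathcal A$ be the event that (\ref{eq:i})--(\ref{eq:iv}) hold. By Step 2, $\PP(\mathcal A_m)\to\PP(\mathcal A)$.

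Let $H'$ be obtained from $H$ by keeping the pairs $(L_x,V_x)$ with $x<m$ and replacing the others by independent copies. We mark the objects associated with $H'$ by primes. Given the coefficients with $x<m$, the events $\mathcal A_m$ and $\mathcal A_m'$ are independent and equally likely. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\PP(\mathcal A_m\cap\mathcal A_m')\geq\PP(\mathcal A_m)^2~.
\end{equation}
We shall show that the left-hand side tends to zero.

Suppose that both events occur, and that $m$ exceeds a large deterministic threshold; in particular, $\chi$ is supported to the left of $m$. Summing (\ref{eq:wr}) over $x<m$, where the coefficients of the two operators agree, we obtain
\begin{equation}\label{eq:green}
\omega\big(\hpsi(m),\hphi(m)\big)=(E-E')\,\langle\psi,\phi\rangle_m~,\qquad\phi\in\mathcal M'~.
\end{equation}
We use this identity twice. First take $\phi=\psi'$. Since $\langle\psi,\psi'\rangle_m\geq1-\frac25-\frac1{25}>\frac12$, we get
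\begin{equation}\label{eq:close}
|E-E'|\leq2\|\hpsi(m)\|\,\|\hpsi'(m)\|\leq2e^{-2\kappa m}~.
\end{equation}
Next take $\phi\in\mathcal N'$, and let $u=\hpsi(m)/\|\hpsi(m)\|$. The first inequality in (\ref{eq:close}) and the bound (\ref{eq:ii}) for $H'$ yield
\[
|\omega(u,\hphi(m))|\leq2\|\hpsi'(m)\|\,\|\phi\|_m\leq2e^{-\kappa m/2}\|\hphi(m)\|~.
\]
In other words, $\dist(u,F')\leq2e^{-\kappa m/2}$, where
\[
N'=\{\hphi(m):\phi\in\mathcal N'\}~,\qquad F'=(JN')^\perp~,\qquad\dim F'=W+1~.
\]

Let $v$ be the orthogonal projection of $u$ onto $F'$, so that $\frac12\leq\|v\|\leq1$. Denote by $\Phi(\cdot)=\Phi_{m+\ell,m}(\cdot)$ the transfer matrix of the \emph{original} operator $H$. As $\|T_x(E)-T_x(E')\|\leq|E-E'|e^{\xi_x}$, the bound (\ref{eq:iv}) implies that
\[
\|\Phi(E')\|\leq e^{M\ell}~,\qquad\|\Phi(E')-\Phi(E)\|\leq\ell\,|E-E'|\,e^{M\ell}~.
\]
Hence, by (\ref{eq:iii}) and (\ref{eq:close}),
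\[
\|\Phi(E')v\|\leq e^{-(\gamma_W(E)+\kappa/2)\ell}+2\ell e^{M\ell-2\kappa m}+2e^{M\ell-\kappa m/2}~.
\]
The first term dominates, because $(\gamma_W(E)+\kappa/2)\ell\leq M\ell\leq\kappa m/8$. Using (\ref{eq:close}) and the uniform continuity of $\gamma_W$ on $I$, we arrive at
\begin{equation}\label{eq:contract}
\|\Phi(E')v\|\leq e^{-(\gamma_W(E')+\kappa/4)\ell}\|v\|~.
\end{equation}

A matrix $g$ of determinant one expands the volume in $F'$ by the same factor by which $(g^{\intercal})^{-1}$ expands the volume in $(F')^\perp=JN'$. For symplectic $g$ we have $(g^{\intercal})^{-1}=JgJ^{-1}$, and therefore
\[
\|{\wedge^{W-1}}g\;e_{N'}\|=\|{\wedge^{W+1}}g\;e_{F'}\|\leq\frac{\|gv\|}{\|v\|}\,\|{\wedge^W}g\|~.
\]
Thus (\ref{eq:contract}) shows that on $\mathcal A_m\cap\mathcal A_m'$
\begin{equation}\label{eq:unlikely}
\frac{\|{\wedge^{W-1}}\Phi(E')\,e_{N'}\|}{\|{\wedge^W}\Phi(E')\|}\leq e^{-(\gamma_W(E')+\kappa/4)\ell}~.
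\end{equation}

Now condition on $H'$. This fixes $E'\in I$ and the isotropic subspace $N'$, and does not affect the distribution of $\Phi(\cdot)$. Apply Proposition~\ref{prop:LD}(b), with $n=\ell$ and $\epsilon=\kappa/10$, to the numerator and to the denominator. Since $\Gamma_{W-1}-\Gamma_W=-\gamma_W$ and $2\epsilon<\kappa/4$, we conclude that
\[
\PP(\mathcal A_m\cap\mathcal A_m')\leq2Ce^{-c\ell}+\PP\big\{[0,\ell)\text{ is not $(\epsilon,\ell)$-tame}\big\}\longrightarrow0~.
\]
By (\ref{eq:CS}), $\PP(\mathcal A)=0$. Claim~\ref{cl:fast} is proved.

The equality $\lambda^-(\psi)=-\gamma_W(E)$ is obtained by the same argument with the two directions exchanged. One keeps the pairs with $x\geq-m$, sums (\ref{eq:wr}) over $x\geq-m$, and uses the product $\Phi_{-m-\ell,-m}$ of inverse matrices, which is also covered by Proposition~\ref{prop:LD}(b).

\paragraph{Step 4: from $\hpsi$ to $\psi$.} It remains to show that $\|\psi(x)\|$ is not exponentially smaller than $\|\hpsi(x)\|$. We consider $x\to+\infty$; the other direction is identical. Fix $0<\delta<1$, and put $y=x+\lfloor\delta x\rfloor$, $n=2x$ and $\epsilon=\kappa\delta/16$. For large $x$ we have $\|\Phi_{y,x}(E)\|\leq e^{M\delta x}$ and $\|\hpsi(y)\|\leq\|\hpsi(x)\|$, and by (\ref{eq:R}) the segments in $[x,y)$ are strongly $(\epsilon,n,E)$-regular.

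Write $\hpsi(x)=\binom{\psi(x)}0+u$ with $u\in D$. If $\|\psi(x)\|\leq\frac12e^{-M\delta x}\|\hpsi(x)\|$, then
\[
\|\Phi_{y,x}(E)u\|\leq\tfrac32\|\hpsi(x)\|\leq3\|u\|~.
\]
On the other hand, (\ref{eq:dir}) bounds the left-hand side from below by $e^{\kappa\lfloor\delta x\rfloor-\kappa\delta x/4}\|u\|$, which is a contradiction for large $x$. Hence eventually
\[
\tfrac12e^{-M\delta x}\|\hpsi(x)\|\leq\|\psi(x)\|\leq\|\hpsi(x)\|~,
\]
and (\ref{eq:thm1}) follows on letting $\delta\to0$. \qed

\subsection{Eigenfunction correlator: proof of Theorem~\ref{thm:3}}

By stationarity we may take $y=0$. Let $\gamma=\min_I\gamma_W$ and $0<\epsilon<\gamma/4$. Let $|x|$ be large, and put $n=2|x|$.

Consider an interval $\Lambda=[a,b]$ containing $0$ and $x$, and a real orthonormal basis of eigenvectors of $H_\Lambda$. Each basis vector $\psi$ with eigenvalue $E\in I$ extends to a solution with $\psi(a-1)=\psi(b+1)=0$. Let $z$ be the site which the strong form of Proposition~\ref{prop:main} assigns to $E$, and set
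\[
\Lambda_*=[a-1,b+1]\cap[-n,n]~,\qquad A_\psi=\max_{t\in\Lambda_*}\|\hpsi(t)\|~,\qquad Y=\{-n,z,z+1,n\}~.
\]
We claim that
\begin{equation}\label{eq:profile}
\|\hpsi(t)\|\leq A_\psi\,e^{C\epsilon n-\gamma\dist(t,Y)}~,\qquad t\in\Lambda_*~.
\end{equation}
Let $[\alpha,\beta]$ be whichever of the intervals $\Lambda_*\cap[-n,z]$, $\Lambda_*\cap[z+1,n]$ contains $t$. If both $\alpha$ and $\beta$ belong to $Y$, then (\ref{eq:profile}) follows from (\ref{eq:shape}). If $\alpha\notin Y$, then $\alpha=a-1$ and $\hpsi(\alpha)\in D$, so (\ref{eq:dir}) gives
\[
\|\hpsi(\alpha)\|\leq e^{2\epsilon n-\gamma_W(E)(\beta-\alpha)}\|\hpsi(\beta)\|~.
\]
In this case the first term in (\ref{eq:shape}) can be dropped, at the price of increasing $C$. Symmetrically, the second term can be dropped if $\beta\notin Y$. These two cases cannot occur together: the two inequalities would give $\gamma(\beta-\alpha)\leq2\epsilon n$, while $\beta-\alpha=b-a+2>n/2$. This proves (\ref{eq:profile}).

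Since $\dist(0,Y)+\dist(x,Y)\geq|x|-1$, we get for $|f|\leq\mathbf 1_I$
\[
\|f(H_\Lambda)_{x,0}\|\leq\sum_\psi\|\psi(x)\|\,\|\psi(0)\|\leq e^{2C\epsilon n-\gamma(|x|-1)}\sum_{t\in\Lambda_*}\sum_\psi\|\hpsi(t)\|^2~.
\]
By orthonormality, $\sum_\psi\|\hpsi(t)\|^2\leq W(1+\|L_{t-1}\|^2)$ for $a\leq t\leq b+1$; also, $\|\hpsi(a-1)\|\leq e^{\xi_{a-1}}\|\hpsi(a)\|$. In view of (\ref{eq:lln}), the double sum is at most $e^{o(n)}$, uniformly in $\Lambda$. Letting $\epsilon\to0$, we obtain (\ref{eq:thm3}).

For the lower bound, let $(E,\psi)$ be a normalised eigenpair of $H$ with $E$ in the interior of $I$. Then $\psi(0)\neq0$. Indeed, one of the segments $[-n,0)$, $[0,n)$ avoids $z$, so if $\hpsi(0)$ belonged to $D$, (\ref{eq:dir}) would contradict the decay of $\hpsi$. As $\Lambda\uparrow\Z$, the operators $H_\Lambda$ converge to $H$ in the strong resolvent sense. Hence $\|f(H)_{x,0}\|\leq Q_I(x,0)$ for continuous $f$ with $|f|\leq\mathbf 1_I$. Letting $f$ tend to $\mathbf 1_{\{E\}}$ and using Theorem~\ref{thm:1}, we find that
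\[
Q_I(x,0)\geq\|\psi(x)\|\,\|\psi(0)\|=e^{-\gamma_W(E)|x|+o(|x|)}~.
\]
If $I$ has positive length and lies in the spectrum, such eigenvalues $E$ are dense in $I$. The continuity of $\gamma_W$ completes the proof. \qed

\section{Properties of transfer matrices}\label{s:tm}

\subsection{Zariski density}

The following argument is of a type familiar in the theory of linear groups; we include it for completeness.

\begin{cl}\label{cl:Z}
If $\mathcal Z\neq\varnothing$, then $\R\setminus\mathcal Z$ is finite.
\end{cl}

\begin{proof}
By Jordan's theorem, there is $r=r(W)$ such that every finite subgroup of $\GL(2W,\mathbb C)$ has an abelian subgroup of index at most $r$, and hence has no irreducible representation of dimension greater than $r$. Consider two irreducible representations of $\Sp(2W,\mathbb C)$: the adjoint one, and the $r$-th symmetric power of $\mathbb C^{2W}$. An infinite proper Zariski closed subgroup is reducible in the first, since it preserves its own Lie algebra. A finite subgroup is reducible in the second. So a subgroup is Zariski dense if and only if it is irreducible in both.

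By Burnside's theorem, this means that in each of the two representations finitely many words in the generators span the full matrix algebra. Choose such words at some $E_0\in\mathcal Z$, and vary $E$, keeping the pairs $(L,V)$ fixed. The spanning property is then guaranteed by the non-vanishing of two polynomials in $E$, neither of which vanishes at $E_0$.
\end{proof}

\subsection{Large deviations: proof of Proposition~\ref{prop:LD}}

We use two classical facts about products of independent, identically distributed invertible matrices $g_x$ with $\EE\log_+\|g_0^{\pm1}\|<\infty$.
\begin{enumerate}
\item[(F1)] If the matrices are block triangular, the top Lyapunov exponent is the largest of the top exponents of the diagonal blocks \cite[Lemma 3.6]{FK}.
\item[(F2)] If the support of $g_0$ has no non-trivial invariant subspace, then $\frac1\ell\EE\log\|g_{\ell-1}\cdots g_0v\|$ converges to the top exponent, uniformly over unit vectors $v$ (\cite{FK}; see also \cite[Corollary III.3.4]{BL}).
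\end{enumerate}
The passage from (F2) to large deviations by means of blocks and a martingale inequality is standard; we combine it with a truncation. For lower deviations of strongly irreducible products without moment assumptions, see P\'eneau \cite{Pen}.

Fix $k$ and $E$. Let $P$ be a subquotient of $\wedge^k\R^{2W}$ under the action of the support of $T_0(E)$, with the induced norm, and let $g_x$ be the action of $T_x(E)$ on $P$. Note that $\log\|g_x^{\pm1}\|\leq W\xi_x$.

\begin{cl}\label{cl:azuma}
Suppose that, for some $\ell\geq1$ and all unit vectors $v\in P$,
\begin{equation}\label{eq:block}
\Big(\Gamma_k-\frac\epsilon{10}\Big)\ell\leq\EE\log\|g_{\ell-1}\cdots g_0v\|\leq\EE\log\|{\wedge^k}\Phi_{\ell,0}\|\leq\Big(\Gamma_k+\frac\epsilon{10}\Big)\ell~.
\end{equation}
Then (\ref{eq:LD}) holds, both as stated and with the norm replaced by $\|g_{b-1}\cdots g_av\|$ for any unit vector $v\in P$. The constants depend only on $W$, $\epsilon$, $R_\epsilon$, $\ell$ and $\EE\xi_0$.
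\end{cl}

\begin{proof}
Since $\|g_{b-1}\cdots g_av\|\leq\|{\wedge^k}\Phi_{b,a}\|$, it suffices to bound the former from below and the latter from above. Divide $[a,b)$ into $q\leq2n/\ell$ blocks of length $\ell$ and a shorter remainder. Let $Y_i$ be the increment of $x\mapsto\log\|g_{x-1}\cdots g_av\|$ across the $i$-th block, and let $Z_i$ be the logarithm of the norm of $\wedge^k$ of the transfer matrix of this block. Then
\[
\sum_iY_i-\Delta\leq\log\|g_{b-1}\cdots g_av\|\leq\log\|{\wedge^k}\Phi_{b,a}\|\leq\sum_iZ_i+\Delta~,
\]
where $\Delta$ is the sum of $W\xi_x$ over the remainder.

Let $\widetilde Y_i$ and $\widetilde Z_i$ be the points of $[-WR_\epsilon\ell,WR_\epsilon\ell]$ nearest to $Y_i$ and $Z_i$. Each truncation changes the variable by at most $W\sum\xi_x\mathbf 1_{\xi_x>R_\epsilon}$, the sum being taken over its block. This has two consequences. First, on a tame segment we may truncate all the terms and discard $\Delta$ at a total cost of at most $\epsilon n/10+WR_\epsilon\ell$. Second, conditionally on the preceding blocks, the expectation of $\widetilde Y_i$ is at least $(\Gamma_k-\epsilon/8)\ell$ and that of $\widetilde Z_i$ is at most $(\Gamma_k+\epsilon/8)\ell$.

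By the Azuma--Hoeffding inequality, outside an event of probability at most $2\exp\big(-\epsilon^2n/(64W^2R_\epsilon^2\ell)\big)$ we have
\[
\sum_i\widetilde Y_i\geq q\ell\,\Gamma_k-\frac{\epsilon n}4-\frac{\epsilon n}2~,\qquad\sum_i\widetilde Z_i\leq q\ell\,\Gamma_k+\frac{\epsilon n}4+\frac{\epsilon n}2~.
\]
The total deviation from $(b-a)\Gamma_k$ is then at most $\frac{17}{20}\epsilon n+W\ell(R_\epsilon+\EE\xi_0)$, which is less than $\epsilon n$ for large $n$.
\end{proof}

To prove (a), take a composition series of $\wedge^k\R^{2W}$ under the action of the support of $T_0(E)$. By (F1), one of its irreducible quotients $P$ has top exponent $\Gamma_k(E)$. By (F2), (\ref{eq:block}) holds for large $\ell$, and Claim~\ref{cl:azuma} applies.

To prove (b), let $P\subset\wedge^k\R^{2W}$ be the span of the vectors $e_F$ with $F$ isotropic. This is the $k$-th fundamental representation of $\Sp(2W,\R)$. It is irreducible, and remains so for every Zariski dense subgroup. The top $k$ right singular vectors of a symplectic matrix $g$ can be chosen to span an isotropic subspace, so the norm of $\wedge^kg$ is attained on $P$, and the top exponent on $P$ is $\Gamma_k(E)$. By dominated convergence, the functions
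\[
h^-_\ell(E)=\min_{v\in P,\ \|v\|=1}\EE\log\|{\wedge^k}\Phi_{\ell,0}(E)v\|~,\qquad h^+_\ell(E)=\EE\log\|{\wedge^k}\Phi_{\ell,0}(E)\|
\]
are continuous. The first is superadditive in $\ell$ and the second is subadditive, whence $h^-_\ell\leq\ell\,\Gamma_k\leq h^+_\ell$. Given $E_0\in I$, (F2) provides $\ell$ such that $h^+_\ell-h^-_\ell<\epsilon\ell/10$ at $E_0$, and therefore in a neighbourhood of $E_0$. In this neighbourhood (\ref{eq:block}) holds, and $\Gamma_k$ is within $\epsilon/10$ of a continuous function. As $\epsilon$ is arbitrary, $\Gamma_k$ is continuous at $E_0$. Finitely many such neighbourhoods cover $I$, so Claim~\ref{cl:azuma} yields uniform constants.

Finally, $\Phi_{b,a}^{-1}$ is a product of the independent matrices $T_x^{-1}$. These generate the same group, and by (\ref{eq:dual}) they have the same norms and the same exponents, so the argument applies to them as well. \qed

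\section{On generalisations}\label{s:gen}

\paragraph{The r\^ole of the assumptions} Some algebraic assumption is needed for (\ref{eq:thm1}). If $H$ is the direct sum of two independent scalar Anderson models, each eigenfunction decays at the rate of its own chain, and this rate may be $\gamma_1$ rather than $\gamma_2$. The next example shows that the restriction to $\{\gamma_W>0\}$ in Theorem~\ref{thm:2} cannot be lifted, even under (C).

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Let $v_x$ be independent and uniformly distributed on $\{0,1\}$, and let
\[
L_x=\begin{pmatrix}1&0&0\\2&1&2\\1&0&1\end{pmatrix},\qquad V_x=\begin{pmatrix}1&0&1\\0&4&2\\1&2&v_x\end{pmatrix}.
\]
Then $\det L_x=1$, and (A) holds. The two values of $V_x$ differ by the projection onto the basis vector $e_3$. If a subspace is invariant under both of them, then so is its orthogonal complement, and one of these two subspaces contains $e_3$. For $v_x=0$, the vectors $e_3$, $V_xe_3=(1,2,0)^\intercal$ and $V_x^2e_3=(1,8,5)^\intercal$ span $\R^3$. Hence (C) holds.

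For $f\in\ell_2(\Z)$ let $\psi(x)=(Uf)(x)=(2f_x,-f_{x+1},0)^\intercal$; the map $U/\sqrt5$ is an isometry. The three terms of (\ref{eq:op}) add up to
\[
\begin{pmatrix}2f_{x+1}\\4f_{x+1}-f_{x+2}\\2f_{x+1}\end{pmatrix}
+\begin{pmatrix}2f_x\\-4f_{x+1}\\2f_x-2f_{x+1}\end{pmatrix}
+\begin{pmatrix}2f_{x-1}-2f_x\\-f_x\\-2f_x\end{pmatrix}
=\begin{pmatrix}2(f_{x+1}+f_{x-1})\\-(f_{x+2}+f_x)\\0\end{pmatrix}.
\]
Thus $HU=UH_0$, where $(H_0f)_x=f_{x+1}+f_{x-1}$. For every realisation, $H$ has a direct summand unitarily equivalent to $H_0$, the spectrum of which is absolutely continuous and fills $[-2,2]$.
\end{proof}

We do not determine the spectral type on $\{\gamma_W=0\}$ in general, and our arguments do not cover distributions without a logarithmic moment.

\paragraph{The half-line} Let $H_+$ be the operator (\ref{eq:op}) on $\{1,2,\dots\}$ with the boundary condition $\psi(0)=0$. The conjecture of \cite{GS} concerns this operator, with identity hopping and under (A) and (C). In that setting $\mathcal Z=\R$, so the conjecture is contained in the following theorem.

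\begin{thm}\label{thm:4}
Assume (A$_0$) and (Z). Almost surely the spectrum of $H_+$ is pure point, every eigenvalue $E\in\mathcal Z$ is simple, and the corresponding eigenfunction satisfies $\lim_{x\to+\infty}\frac1x\log\|\psi(x)\|=-\gamma_W(E)$.
\end{thm}

\begin{proof}
The finite set $\R\setminus\mathcal Z$ carries no continuous spectrum, so we fix a compact interval $I\subset\mathcal Z$. For spectrally almost every $E\in I$ there is a solution $\psi\neq0$ with $\hpsi(0)\in D$ which is polynomially bounded for $x\geq0$. Let $z$ be the site given by the strong form of Proposition~\ref{prop:main}. If $z>0$, then (\ref{eq:dir}) yields
\[
e^{\gamma_W(E)z-2\epsilon n}\|\hpsi(0)\|\leq\|\hpsi(z)\|\leq e^{o(n)}~.
\]
Hence $z\leq3\epsilon n/\gamma_W(E)$ for large $n$. As in Section~\ref{s:pf2}, we deduce the parts of (\ref{eq:R}), (\ref{eq:lyapreg}) and (\ref{eq:filt}) which refer to the positive half-line. In particular, $\psi$ decays exponentially, and the spectrum is pure point.

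In Section~\ref{s:pf1}, let $\mathcal M$ now be the $W$-dimensional space of solutions with $\phi(0)=0$, and restrict all the sums and norms to $x\geq0$. Since $D$ is isotropic, the subspaces $\{\hphi(m):\phi\in\mathcal M\}$ are isotropic, and summation of (\ref{eq:wr}) over $0\leq x<m$ gives (\ref{eq:green}). Apart from the bound on $\sum_{x<0}\|\phi(x)\|^2$, which is no longer needed, these were the only uses of the decay at $-\infty$. Steps 1--4 therefore apply without further change.
\end{proof}

\end{document}
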